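\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\TT{\mathbb T}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\ep{\varepsilon}
\newcommand\cO{\mathcal O}
\newcommand\cK{\mathcal K}
\newcommand\cE{\mathcal E}
\newcommand\cB{\mathcal B}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\cP{\mathcal P}
\newcommand\cX{\mathcal X}
\newcommand\cV{\mathcal V}
\newcommand\sfc{\mathsf c}
\newcommand\sfs{\mathsf s}
\newcommand\tn[1]{{|\!|\!|}#1{|\!|\!|}}

\begin{document}

\title[Gevrey regularizing effect for hard potentials]{Gevrey regularizing effect for the non-cutoff Boltzmann equation with hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

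\begin{abstract}
Alexandre, Morimoto, Ukai, Xu and Yang proved that a non-vacuum solution of the non-cutoff Boltzmann equation, with five derivatives and all polynomial moments on an open set of space-time, is $C^\infty$ there. We show that the same hypotheses imply Gevrey regularity in $(x,v)$ if and only if the kinetic exponent satisfies $\gamma\ge1$. For $0<\gamma\le1$, one exponential moment gives interior Gevrey regularity in all variables. For Gaussian tails the index is $1+(3-\gamma)/(4s)$, and for power law kernels it is optimal for every $0<s<1$. Periodic solutions need no exponential moment: their index in $(x,v)$ is $\max\{1,1/(2s)\}$ whenever $\gamma\ge0$. None of these regularity results assumes smallness.
\end{abstract}

\maketitle

\section{Introduction}

We study the interior regularity of solutions of the Boltzmann equation
\begin{equation}\label{eq}
Tf=Q(f,f),\qquad T=\partial_t+v\cdot\nabla_x,
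\end{equation}
where $v\in\RR^3$ and $(t,x)$ ranges over an open set $\cO\subset\RR\times\RR^3$. No initial or boundary condition is prescribed. With the usual abbreviations,
\begin{gather*}
Q(g,h)=\int_{\RR^3}\int_{\mathbb S^2}B\,(g'_*h'-g_*h)\,d\sigma\,dv_*,\\
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=v+v_*-v'.
\end{gather*}
The cross-section is $B=\Phi(|v-v_*|)b(\cos\theta)$, supported in $\theta\le\pi/2$, where $\theta$ is the angle between $v-v_*$ and $\sigma$. We allow both the modified and the power law kinetic factor:
\begin{equation}\label{Phi}
\Phi(r)=\la r\ra^\gamma\ \text{ with }\gamma\in\RR,\qquad\text{or}\qquad\Phi(r)=r^\gamma\ \text{ with }\gamma\ge0.
\end{equation}
The angular factor is non-negative and, for some $0<s<1$,
\begin{equation}\label{b}
c\,\theta^{-1-2s}\le\sin\theta\,b(\cos\theta)\le C\theta^{-1-2s}.
\end{equation}
The lower bound is required only for small $\theta$. The potential $r^{-(p-1)}$ gives $\gamma=\frac{p-5}{p-1}$ and $s=\frac1{p-1}$, and it is hard when $p>5$.

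We call $f$ a \emph{regular solution} on $\cO$ if it solves \eqref{eq}, belongs to $C^\infty(\cO;\mathcal S(\RR^3))$, is non-negative, and satisfies $\int f(t,x,v)\,dv>0$ on $\cO$. For the modified factor, Alexandre, Morimoto, Ukai, Xu and Yang \cite[Theorem 1.1]{AMUXY} proved that a non-negative non-vacuum solution is regular as soon as $\la v\ra^lf\in H^5$, locally in $(t,x)$, for every $l$. Power law factors were treated in \cite{AMUXY3,CH}. For periodic solutions, Imbert and Silvestre \cite{IS} derived $C^\infty$ estimates from bounds on the hydrodynamic quantities alone.

The gain of Gevrey regularity is mentioned as an open problem in \cite{AMUXY}. For the Cauchy problem near a Maxwellian, the index $(1+2s)/(2s)$ was obtained by Chen, Hu, Li and Zhan \cite{CHLZ} and by Duan, Li and Liu \cite{DLL}. Chen, Li and Xu \cite{CLX} reached $\max\{1,1/(2s)\}$ for small perturbations on the torus with hard potentials, and checked on a model equation that this index is sharp. The Gevrey radius is studied in \cite{LLW}. See also \cite{ZY} for solutions with Maxwellian decay and \cite{HJL} for soft potentials. These works concern the Cauchy problem on the torus or the whole space. In the local setting of \cite{AMUXY} there is a further difficulty: a particle of speed $R$ brings in oscillations from outside in time $1/R$, and collisions have only that long to damp them.

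We write $f\in G^{q_t,q_x,q_v}(\cO)$ if for every compact $\cK\subset\cO$ there is $C$ such that
\[
\sup_{\cK\times\RR^3}|\partial_t^j\partial_x^\alpha\partial_v^{\alpha'}f|\le C^{1+j+|\alpha|+|\alpha'|}(j!)^{q_t}(\alpha!)^{q_x}(\alpha'!)^{q_v}
\]
for all $j,\alpha,\alpha'$. We say that $f$ is \emph{of index $q$} in a group of variables if this holds, with exponent $q$, for the derivatives in those variables. All these bounds are uniform in $v$.

The first theorem decides when the conclusion of \cite[Theorem 1.1]{AMUXY} can be raised to a Gevrey class with no further hypothesis.

\begin{theo}\label{T1}
Assume \eqref{Phi} and \eqref{b}.

{\rm(1)} If $\gamma\ge1$, every regular solution is of index
\[
q=\max\Big\{\frac1{2s},\ \frac2{\gamma+2s-1},\ 1+\frac1\gamma\Big\}\quad\text{in }(x,v).
\]

{\rm(2)} If $\gamma<1$, there is a regular solution which is of no finite index in $x$.
\end{theo}

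For the physical hard potentials, therefore, some additional information is needed. One exponential moment is enough.

\begin{theo}\label{T2}
Let $0<\gamma\le1$, $0<s<1$ and $0<\beta\le2$. Let $f$ be a regular solution such that, for every compact $\cK\subset\cO$,
\begin{equation}\label{mom}
e^{c|v|^\beta}f\in L^1(\cK\times\RR^3)\quad\text{for some }c>0.
\end{equation}
Set
\[
q_x=\frac{\beta+1+2s-\gamma}{2s\beta},\qquad q_t=q_x+\frac1\beta,\qquad q_v=\frac{1+q_x}{1+2s}.
\]
Then $f$ is of index $q_t$ in $(t,x,v)$. If $s\le1/2$, then moreover $f\in G^{q_t,q_x,q_v}(\cO)$.
\end{theo}

Periodicity is also enough, and it gives a better index.

\begin{theo}\label{T3}
Let $\gamma\ge0$ and $0<s<1$. Every regular solution on $]T_1,T_2[\times\TT^3$ is of index $\max\{1,1/(2s)\}$ in $(x,v)$. In particular it is real analytic in $(x,v)$ if $s\ge1/2$. The constant at time $t$ depends only on the kernel, on $\nu>0$, and on a lower bound for the mass density and finitely many Schwartz seminorms of $f$ on $[t-\nu,t]\times\TT^3$.
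\end{theo}

The last theorem shows that the main indices are optimal for the nonlinear equation itself.

\begin{theo}\label{T4}
Let $\Phi(r)=r^\gamma$, let \eqref{b} hold on all of $]0,\pi/2]$, and let $0<\ep'<1$.

{\rm(1)} Let $0<\gamma\le1$, $0<s<1$ and $\beta=2$. There is a regular solution satisfying \eqref{mom} which is neither of index $q_t-\ep'$ in $t$ nor of index $q_x-\ep'$ in $x$.

{\rm(2)} Let $\gamma\ge0$ and $s\le1/2$. There is a periodic regular solution which is not of index $1/(2s)-\ep'$ in $x$.
\end{theo}

\begin{rema}
With Gaussian tails, the optimal interior index in all variables is thus $1+(3-\gamma)/(4s)$. For the inverse power laws with $p>5$ it equals $(p+3)/2$, and the optimal index in $(x,v)$ is $(p+2)/2$. When $\gamma>0$, Theorem \ref{T2} applies with $\beta=2$ to the solutions of \cite[Theorem 1.2]{AMUXY}, on the set where they are shown there to be smooth.
\end{rema}

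\begin{rema}
Take the kernel of Theorem \ref{T4} with $\gamma>0$ and $\gamma+2s\le2$. Consider a periodic regular solution on $]0,T_2[$ whose mass density is bounded above and below and whose energy and entropy densities are bounded above. By \cite{IS}, these bounds control all its Schwartz seminorms on $[\tau,T_2[$, for each $\tau>0$. By Theorem \ref{T3} they also control a Gevrey norm of index $\max\{1,1/(2s)\}$, uniformly in time.
\end{rema}

\begin{rema}
We do not claim optimality for the index in Theorem \ref{T1}(1), for $q_v$, or for $\beta<2$. When $s>1/2$ and $\beta=2$, our results only place the best interior index in $x$ alone between $q_x$ and $q_t$.
\end{rema}

The proofs differentiate the equation along its symmetries. The use of combinations of $\nabla_x$ and $\nabla_v$ with time-dependent coefficients to reach sharp Gevrey indices is due to \cite{CaoLX,CLX}. Quadratic forms with a mixed term are familiar from hypocoercivity \cite{H,V}. Here we add the generators of rotations and dilations. Their velocity parts grow linearly in $v$, so a mixed term built from them cancels the flux through a spatial cutoff at all speeds at once. This is what lets us profit from the factor $|v|^\gamma$. The lower bounds are obtained by making the collision frequency complex.

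Section \ref{S2} collects estimates on the collision operator. Section \ref{S3} proves the regularity statements, and Section \ref{S4} constructs the examples.

\section{Estimates on the collision operator}\label{S2}

We need upper and lower bounds in one and the same norm, with polynomial weights. Closely related estimates appear in \cite{GS,He,HTT,AMSY}, and we prove the form that we use. We write $\|u\|_{L^p_k}=\|\la v\ra^ku\|_{L^p}$, and similarly for $H^s_k$.

Put $\sfc=\cos\frac\theta2$ and $\sfs=\sin\frac\theta2$, and let $\varphi$ be the azimuth of $\sigma$. Since $|v'-v_*|=\sfc|v-v_*|$ and $|v'-v|=\sfs|v-v_*|$, rotation invariance gives, for fixed $\theta$,
\begin{equation}\label{cv}
\iint u(v')\frac{d\varphi}{2\pi}\,dv=\sfc^{-3}\int u,\qquad\iint u(v')\frac{d\varphi}{2\pi}\,dv_*=\sfs^{-3}\int u.
\end{equation}
Define
\begin{gather*}
D_{v_*}(u)=\iint b\,|u'-u|^2d\sigma\,dv,\qquad[u]^2=D_0(\la v\ra^{\gamma/2}u)+\|u\|^2_{H^s_{\gamma/2}},\\
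\cE_g(u)=\iiint B|g_*||u'-u|^2d\sigma\,dv\,dv_*+\iint\Phi|g_*||u|^2dv\,dv_*.
\end{gather*}

\subsection{Upper bound estimates}

Let $\tilde u_\ell(\tau)$ be the Fourier transform in $r\in\RR$ of the component of $e^{3r/2}u(e^r\omega)$ on the spherical harmonics of degree $\ell$.

\begin{lemm}\label{L1}
We have
\begin{gather}
D_0(u)+\|u\|_{L^2}^2\approx\sum_\ell\int(1+\ell^{2s}+|\tau|^s)\|\tilde u_\ell(\tau)\|^2_{L^2(\mathbb S^2)}d\tau,\label{mellin}\\
|(Q(g,h),u)_{L^2}|\le C\cE_g(h)^{1/2}\cE_g(u)^{1/2}.\label{sector}
\end{gather}
\end{lemm}

\begin{proof}
Take $v_*=0$ and set $\mathcal Mu=\int b\,(u-\sfc^{3/2}u')\,d\sigma$. The angle between $v$ and $v'$ is $\theta/2$. By the Funk--Hecke formula, $\mathcal M$ multiplies $\tilde u_\ell(\tau)$ by
\[
\lambda_\ell(\tau)=\int b\,\big(1-P_\ell(\sfc)\,\sfc^{i\tau}\big)\,d\sigma,
\]
where $P_\ell$ is the Legendre polynomial. The bracket is $O(\min\{1,(\ell^2+|\tau|)\theta^2\})$, so $|\lambda_\ell(\tau)|\le C(\ell^{2s}+|\tau|^s)$. The real part of the bracket is non-negative. It is at least $1/2$ where $\pi/3\le|\tau\log\sfc|\le2\pi/3$, and also where $\theta\ge C/\ell$, since $|P_\ell(\sfc)|\le C(\ell\theta)^{-1/2}$. Hence $1+\operatorname{Re}\lambda_\ell(\tau)\approx1+\ell^{2s}+|\tau|^s$. By \eqref{cv},
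\[
2\operatorname{Re}(\mathcal Mu,u)=\iint b\,|u-\sfc^{3/2}u'|^2,
\]
and \eqref{mellin} follows because $\sfc=1+O(\theta^2)$.

Next, $(Q(g,h),u)=\int g_*\iint B\,h(u'-u)$. Fix $v_*$, translate it to the origin, and put $H=\Phi^{1/2}h$, $U=\Phi^{1/2}u$. As $|r\Phi'|\le C\Phi$, we have $\Phi^{1/2}(|v|)u'=(1+O(\theta^2))U'$. The inner integral is therefore $-(H,\mathcal MU)+O(\|H\|_{L^2}\|U\|_{L^2})$. By the first part it is at most
\[
C\big(D_0(H)+\|H\|^2_{L^2}\big)^{1/2}\big(D_0(U)+\|U\|^2_{L^2}\big)^{1/2}.
\]
Also $D_0(U)\le2\iint B|u'-u|^2+C\|U\|^2_{L^2}$, and likewise for $H$. The Cauchy--Schwarz inequality in $v_*$ gives \eqref{sector}.
\end{proof}

From \eqref{mellin} and interpolation we get
\begin{equation}\label{up}
[u]\le C\big(\|u\|_{L^2_{\gamma/2}}+\|\nabla u\|_{L^2_{\gamma/2+1}}\big),\qquad[u]\le C\|u\|_{H^s_{\gamma/2+s}}.
\end{equation}
If $|\phi|+\la v\ra|\nabla\phi|\le1$, then $|\phi'-\phi|\le C\theta$ for $v_*=0$, and so $[\phi u]\le C[u]$.

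\subsection{Coercivity estimates}

Call $g$ \emph{$\ep_0$-nondegenerate} if $g\ge\ep_0\mathbf 1_E$ on $\RR^3$ for a set $E\subset\{|v|\le1/\ep_0\}$ of measure at least $\ep_0$.

\begin{lemm}\label{L2}
There is $l_0$ such that $\cE_g(u)\le C\|g\|_{L^1_{l_0}}[u]^2$. If $g$ is $\ep_0$-nondegenerate, then $\cE_g(u)\ge c[u]^2$ with $c=c(\ep_0)>0$.
\end{lemm}

\begin{proof}
Let $U=\la v\ra^{\gamma/2}u$. We use two facts from \cite{ADVW}. With $\eta^\pm=(\eta\pm|\eta|\sigma)/2$,
\[
D_{v_*}(U)=(2\pi)^{-3}\iint b\Big(\frac\eta{|\eta|}\cdot\sigma\Big)|\hat U(\eta)-e^{-iv_*\cdot\eta^-}\hat U(\eta^+)|^2d\sigma\,d\eta,
\]
and, for $E$ as above, $\|U\|^2_{H^s}\le C\int_ED_{v_*}(U)\,dv_*+C\|U\|^2_{L^2}$. The first fact and \eqref{cv} give
\begin{equation}\label{shift}
|D_{v_*}(U)^{1/2}-D_0(U)^{1/2}|\le C|v_*|^s\|U\|_{H^s}.
\end{equation}
All points of the segment $[v,v']$ are at comparable distance from $v_*$. Hence $\la v\ra^{\gamma/2}/\la v'\ra^{\gamma/2}=1+O(\theta\la v_*\ra^N)$ for some $N$. So each of $D_{v_*}(U)$ and $\iint b\la v\ra^\gamma|u'-u|^2$ is at most twice the other plus $C\la v_*\ra^{2N}\|U\|_{L^2}^2$. Since $\Phi\le C\la v\ra^\gamma\la v_*\ra^{|\gamma|}$, the upper bound follows. We also obtain
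\[
[u]^2\le C\int_E\iint b\la v\ra^\gamma|u'-u|^2+C\|U\|_{L^2}^2.
\]
The last term and the part $|v-v_*|\ge\ep$ of the integral are at most $C_\ep\cE_g(u)$. The remaining part is absorbed for small $\ep$, because
\[
\iint_{|v-v_*|\le\ep}b|u'-u|^2\le C\ep^{2s}\iint_{B_\ep(v_*)^2}\frac{|u(y)-u(z)|^2}{|y-z|^{3+2s}}\,dy\,dz.
\]
To see this, scale to $\ep=1$, compare $u(v)$ and $u(v')$ with the mean of $u$ on $B_1(v_*)\cap B_\theta(v)$, use \eqref{cv}, and integrate in $\theta$.
\end{proof}

\subsection{Estimates with weights}

For an even integer $l$ let $W=\la v\ra^l$ and
\[
(u,w)_l=(Wu,Ww)_{L^2},\qquad\|u\|=\|Wu\|_{L^2},\qquad\tn u=[Wu].
\]
The dual norm is $\|u\|_*=\sup\{|(u,w)_l|:\tn w\le1\}$.

\begin{prop}\label{P3}
Given $\ep_0>0$, the following hold for every sufficiently large even $l$. First,
\begin{equation}\label{tri}
\|Q(g,h)\|_*\le C\big(\|g\|\,\tn h+\tn g\,\|h\|\big).
\end{equation}
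Second, if $g$ is $\ep_0$-nondegenerate and $\|g\|_{L^1_{l_0}}+\|h\|_{L^1_{l_0}}\le1/\ep_0$, then
\begin{equation}\label{coer}
(Q(g,u)+Q(u,h),u)_l\le-c\tn u^2+C\big(1+\|g\|^2_{L^2_{l+\gamma/2}}+\tn h^2\big)\|u\|^2.
\end{equation}
Third, if $\Phi$ is replaced by $\Phi_p=(\kappa_0+r\partial_r)^p\Phi$ with $\kappa_0\in\{2,3\}$, then \eqref{tri} holds with constant $C^{p+1}p!$.
\end{prop}

\begin{proof}
With a suitable origin for $\varphi$,
\begin{equation}\label{pov}
|v'|^2=\sfc^2|v|^2+\sfs^2|v_*|^2+2\sfc\sfs|v\wedge v_*|\cos\varphi.
\end{equation}
Add $1$, raise to the power $l/2$, and use Young's inequality. This gives
\[
W'=W(\sfc^l+a_1\cos\varphi)+a_2+a_3,
\]
where $a_1$ is independent of $\varphi$ and
\[
|a_1|\le C_l\theta\frac{\la v_*\ra}{\la v\ra},\qquad|a_2|\le C_l\theta^2\frac{\la v_*\ra^2}{\la v\ra^2}W,\qquad|a_3|\le2\sfs^lW_*.
\]
Put $H=Wh$ and $U=Wu$. Then $(Q(g,h),u)_l=J_0+J_1+J_2+J_3$, with
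\[
J_0=\iiint Bg_*H(\sfc^lU'-U),\qquad J_1=\iiint Bg_*Ha_1\cos\varphi\,(U'-U),
\]
and $J_i=\iiint Bg_*h\,a_iU'$ for $i=2,3$. Enlarge $l_0$ by a fixed amount. Lemmas \ref{L1} and \ref{L2}, the Cauchy--Schwarz inequality and the first formula in \eqref{cv} give
\[
|J_0|\le C_l\|g\|_{L^1_{l_0}}[H][U],\qquad|J_1|+|J_2|\le C_l\|g\|_{L^1_{l_0}}\|H\|_{L^2_{\gamma/2-1}}[U].
\]
The second formula in \eqref{cv} and $\Phi(|v-v_*|)\le\sfs^{-|\gamma|}\Phi(|v-v'|)$ give
\[
|J_3|\le\ep_l\|h\|_{L^1_{l_0}}\|g\|_{L^2_{l+\gamma/2}}\|U\|_{L^2_{\gamma/2}},\qquad\ep_l=C\int b\,\sfs^{l-(3+|\gamma|)/2}d\sigma.
\]
Here $\ep_l\to0$ as $l\to\infty$. This proves \eqref{tri}.

For $(Q(g,u),u)_l$ we write in $J_0$
\[
U(\sfc^lU'-U)=-\tfrac12\sfc^l(U'-U)^2+\tfrac12\sfc^l(U'^2-U^2)-(1-\sfc^l)U^2.
\]
By \eqref{cv}, the middle term contributes at most $C\iint\Phi g_*U^2$, with $C$ independent of $l$. On the other hand $\int b(1-\sfc^l)\,d\sigma\to\infty$. So for large $l$ Lemma \ref{L2} gives
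\[
J_0\le-c_l[U]^2-\|U\|^2_{L^2_{\gamma/2}}.
\]
The last term absorbs the term $J_3$ of $(Q(u,h),u)_l$ once $\ep_l\le\ep_0$. All the other terms are bounded by
\[
C_l\big(\|U\|_{L^2_{\gamma/2-1}}+(\|g\|_{L^2_{l+\gamma/2}}+\tn h)\|u\|\big)[U].
\]
Since $\|U\|_{L^2_{\gamma/2-1}}\le\ep[U]+C_\ep\|u\|$, we get \eqref{coer}.

Finally, Cauchy's estimates in the variable $\log r$ give $|\Phi_p|+|r\Phi_p'|\le N\Phi$ with $N=C^{p+1}p!$. The kernel $2\Phi+\Phi_p/N$ is comparable to $\Phi$ and its derivative in $\log r$ is $O(\Phi)$. Nothing else was used for \eqref{tri}, so the last assertion follows by linearity.
\end{proof}

The next lemma will control the commutators with the transport operator. The parameter $R$ runs over $1,2,4,\dots$. A function $c(v)$ is \emph{of size $c_R$} if $|\partial^\alpha c|\le C_\alpha c_RR^{-|\alpha|}$ where $\la v\ra\approx R$.

\begin{lemm}\label{L4}
Let $s\le a\le2s$ and $y=p(v)\cdot\nabla_vw$. Let $c$ and $p$ be of sizes $c_R$ and $p_R$. If $a\le1$, or if $u=y$, then
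\[
|(cu,y)_l|\le C\kappa\,\tn u\,\tn y^{1-a}\tn w^a,\qquad\kappa=\sup_Rc_R\,p_R^a\,R^{a-2s-\gamma}.
\]
\end{lemm}

\begin{proof}
Take a dyadic partition $\sum\phi_R^2=1$ and set
\[
|u|_{r,R}=R^{l+\gamma/2+s-a}\|\la RD_v\ra^r\phi_Ru\|_{L^2}.
\]
Then $\sum_R|u|_{a/2,R}^2\le C\tn u^2$. For $a=2s$ this follows from the $H^s$ part of the norm. For $a=s$ it follows from \eqref{mellin}, which controls the $H^{s/2}$ norm on the cylinder $\RR\times\mathbb S^2$; the piece $R=1$ is again controlled by $H^s$. The other values of $a$ follow by interpolation.

If $a\le1$, the $R$-th piece of the scalar product is at most
\[
Cc_RR^{2a-2s-\gamma}|u|_{a/2,R}|y|_{-a/2,R},
\]
and
\[
|y|_{-a/2,R}\le|y|_{a/2,R}^{1-a}|y|_{a/2-1,R}^a,\qquad|y|_{a/2-1,R}\le C\frac{p_R}R\sum_{R'\approx R}|w|_{a/2,R'}.
\]
Sum by H\"older's inequality. If $u=y$, use $|y|_{0,R}^2\le|y|_{a/2,R}^{2-a}|y|_{a/2-1,R}^a$ instead.
\end{proof}

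These estimates extend, with the same constants, to functions with values in Euclidean spaces and their tensor products. It suffices to sum over orthonormal bases.

\section{Gevrey regularizing effect}\label{S3}

We treat four cases together:
\begin{itemize}
\item[(A)] Theorem \ref{T1}(1);
\item[(B)] Theorem \ref{T2} with $s\le1/2$;
\item[(C)] Theorem \ref{T2} with $s>1/2$;
\item[(D)] Theorem \ref{T3}.
\end{itemize}
In (B) and (C), a parameter $K\ge1$ separates the bulk of the velocities from the tail.

\subsection{Initialization}

Work in a fixed compact ball of $\cO$, or in a compact time slab in case (D). There $f$ is uniformly nondegenerate, and we fix $l$ so that Proposition \ref{P3} applies with $g=h=f$. Let $(t_1,x_1)$ be at distance at least $4\nu$ from the boundary, where $0<\nu\le1$. In (D) only the times in $[t_1-\nu,t_1]$ will be used. With $\delta$ as below, replace $f$ by $f(t_1+\nu(t-\delta),x_1+\nu x,v)$. Then $Tf=\nu Q(f,f)$, and the point of interest is $(\delta,0)$. Constants never depend on $K$ or on the order of differentiation. They may depend on $\nu$ only in (A) and (D).

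In case (B) let $\delta=K^{-1+\gamma/(1+2s)}$ and take the vector fields
\[
Z=\big(\delta K^{-1}\partial_t,\ \delta\nabla_x,\ t\nabla_x+\nabla_v,\ \delta(x\cdot\nabla_x+v\cdot\nabla_v),\ \delta(x\wedge\nabla_x+v\wedge\nabla_v)\big).
\]
For a vector $z=(\tau,\xi,z_1,z_2,z_3)$ of the same shape, put $h=(\tau,\xi)$ and
\begin{gather*}
y=(\eta,\rho,\omega)=(z_1-t\xi/\delta,\ z_2-x\cdot\xi,\ z_3-x\wedge\xi),\\
P=\xi\cdot\eta-2(x\cdot\xi)\rho-2(x\wedge\xi)\cdot\omega-5\tau\rho.
\end{gather*}
If $z=Zw$, then $y=(\nabla_vw,\ \delta v\cdot\nabla_vw,\ \delta v\wedge\nabla_vw)$. Case (A) is the same with $\delta=1$ and with the first field, and $\tau$, deleted.

In case (C) let $\delta=1/K$ and
\[
Z=\big(\delta\partial_t,\ \delta\nabla_x,\ t\partial_t-v\cdot\nabla_v,\ t\nabla_x+\nabla_v\big).
\]
For $z=(h,z_1)\in\RR^4\times\RR^4$, put $y=z_1-th/\delta$ and $P=5h\cdot y$. If $z=Zw$, then $y=(-v\cdot\nabla_vw,\nabla_vw)$. Case (D) is the same with $\delta=1$ and only the fields $\nabla_x$ and $t\nabla_x+\nabla_v$.

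In each case the fields span a Lie algebra with bounded structure constants. They commute with $T$, except that $TZ_i=(Z_i+1)T$ for $Z_i=t\partial_t-v\cdot\nabla_v$. They obey Leibniz' rule on $Q$, except for an extra term due to the dilation:
\[
v\cdot\nabla_vQ_\Phi(g,h)=Q_\Phi(v\cdot\nabla_vg,h)+Q_\Phi(g,v\cdot\nabla_vh)+Q_{(3+r\partial_r)\Phi}(g,h).
\]
Hence the tensor $F_n=(Z_{i_1}\cdots Z_{i_n}f)$ satisfies
\begin{equation}\label{Fn}
TF_n=\nu\big(Q(f,F_n)+Q(F_n,f)+N_n\big),\qquad N_n=\sum e^{\otimes I_0}\otimes Q_{\Phi_{|I_0|}}(F_{I_1},F_{I_2}).
\end{equation}
The sum runs over the partitions $I_0\sqcup I_1\sqcup I_2$ of the $n$ slots with $|I_1|,|I_2|<n$. Here $F_I$ is $F_{|I|}$ placed in the slots $I$, and $e$ is a constant vector with $|e|\le1$.

\subsection{The quadratic form}

Let $\zeta=t/\delta-|x|^2$, except that $\zeta=t$ in (D). We work on $\cP=\{\zeta>0,\ t\le\delta\}$. Put $\bar m=16/s$. For $\bar m/2\le m\le\bar m$ define
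\[
A_m(z)=\varkappa^2\big(|h|^2+m\zeta^{-1}P+M_0\zeta^{-2}|y|^2\big),\qquad\varkappa^2=e^{-\lambda t/\delta}\zeta^m.
\]
The constant $M_0$ is fixed so that the bracket is comparable to $|h|^2+\zeta^{-2}|y|^2$. The constant $\lambda$ will be chosen below. Let $\dot A=TA_m+\lambda\delta^{-1}A_m$, where $T$ acts on the coefficients at fixed $z$.

In (B) and (C), let $\phi=\phi_0(v/K)$ be a smooth cutoff with $0\le\phi\le1$, equal to $1$ for $|v|\le K$ and to $0$ for $|v|\ge2K$. In (A) and (D) let $\phi=1$. Put $\Lambda=\delta^{-1}+|v|$, except that $\Lambda=1$ in (D).

\begin{lemm}\label{L5}
For all $v$ we have $|\dot A|\le C\Lambda\zeta^{-1}A_m$. On the support of $\phi$,
\begin{align}
\dot A&\le\varkappa^2\big(\zeta^{-4}\Theta+5m\zeta^{-1}\tau(K\tau+v\cdot\xi)\big)&&\text{in {\rm(A), (B)}},\label{AB}\\
\dot A&\le C\delta^{-1}\big(A_m+\varkappa^2\zeta^{-4}|y|^2\big)&&\text{in {\rm(C), (D)}}.\label{CD}
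\end{align}
Here $\Theta$ is a sum of products of a component of $(h,y)$ with a component of $y$. Its coefficients have the form $c_0\delta^{-1}+c_1\cdot v$, with $c_0,c_1$ bounded functions of $(t,x)$. The constants do not depend on $\lambda$.
\end{lemm}

\begin{proof}
In (A) and (B) we have $T\zeta=\delta^{-1}-2x\cdot v$ and $Ty=-(\xi/\delta,\ v\cdot\xi,\ v\wedge\xi)$. The identity $(x\cdot\xi)(v\cdot\xi)+(x\wedge\xi)\cdot(v\wedge\xi)=(x\cdot v)|\xi|^2$ gives
\[
TP=-(T\zeta)|\xi|^2+5\tau\,v\cdot\xi-2(v\cdot\xi)\rho-2(v\wedge\xi)\cdot\omega.
\]
So the terms in $|\xi|^2$ cancel exactly in $\dot A$. The only terms free of $y$ are
\[
m\varkappa^2\zeta^{-1}\big((T\zeta)\tau^2+5\tau\,v\cdot\xi\big).
\]
They are absent in (A), and in (B) we have $T\zeta\le5K$ for $|v|\le2K$. This proves \eqref{AB}.

In (C) and (D), $Ty=-h/\delta$. The terms free of $y$ are $m\varkappa^2\zeta^{-1}(T\zeta-5/\delta)|h|^2$, which is non-positive on the support of $\phi$. In all cases the other terms are $O(\Lambda\varkappa^2(\zeta^{-2}|h||y|+\zeta^{-3}|y|^2))$. This gives \eqref{CD} and the first assertion.
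\end{proof}

We use two norms on $n$-tensors. The subscript $\circ$ refers to the form $A_{\bar m}^{\otimes n}$. For $n\ge4$, the subscript $n$ refers to $A_{m_n}^{\otimes n}$, where $m_n=\bar m(1-2/n)$. The brackets defining $A_{m_n}$ and $A_{\bar m}$ agree within a factor $1+C/n$. Therefore
\begin{equation}\label{eqv}
|F|_n\approx\zeta^{-\bar m}|F|_\circ\quad\text{uniformly in }n.
\end{equation}
The factor $\zeta^{-\bar m}$ will pay for the Sobolev embedding in $x$.

\subsection{Energy estimate}

For $n\ge4$ let $\mathcal D_n=\nu\tn{F_n}_n^2+n\delta^{-1}\|F_n\|_n^2$ and
\begin{gather*}
X_n^2=\sup_{0<t\le\delta}\int_{\zeta>0}\|F_n\|_n^2\,dx+\int_\cP\mathcal D_n,\qquad\cN_n^2=\nu\int_\cP\|N_n\|_{*,n}^2,\\
\cT_n^2=n\int_\cP\int(1-\phi)W^2\Lambda\zeta^{-1}|F_n|_n^2\,dv.
\end{gather*}
Set $X_n=1$ for $n\le3$. Let $a=\min\{2s,1,s+\frac{\gamma-1}2\}$ in (A), and $a=2s$ otherwise. Define
\[
L_n=\begin{cases}n^{1+1/\gamma}+n^{1/a}&\text{in (A)},\\ n+(n/(\nu\delta))^{1/(2s)}&\text{in (B)},\\ n+(nK^{1+2s-\gamma}/\nu)^{1/(2s)}&\text{in (C)},\\ n+n^{1/(2s)}&\text{in (D)}.\end{cases}
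\]

\begin{prop}\label{P6}
For a suitable constant $\lambda$ and all $n\ge10$,
\begin{equation}\label{rec}
X_n\le C\big(L_nX_{n-1}+\cN_n+n\cN_{n-1}+\cT_n\big).
\end{equation}
\end{prop}

\begin{proof}
Take $m=m_n$. Let $\dot A^{(j)}$ be the form with $\dot A$ in slot $j$ and $A_m$ in the other slots. The weight vanishes to high order at $\zeta=0$, so
\begin{multline}\label{en}
\frac d{dt}\int\|F_n\|_n^2\,dx+\frac{\lambda n}\delta\int\|F_n\|_n^2\,dx\\
=2\int(TF_n,F_n)_{l,n}\,dx+\sum_{j=1}^n\iint W^2\dot A^{(j)}(F_n)\,dv\,dx.
\end{multline}
We estimate the right side at fixed $(t,x)$, with constants independent of $\lambda$. By \eqref{Fn} and \eqref{coer},
\[
2(TF_n,F_n)_{l,n}\le-c\nu\tn{F_n}_n^2+C\|F_n\|_n^2+C\nu\|N_n\|_{*,n}^2.
\]
In the last term of \eqref{en}, insert $1=\phi+(1-\phi)$. By Lemma \ref{L5} the second part contributes at most $C\cT_n^2$ after integration.

\emph{Reordering.} Put $w=F_{n-1}$ and measure it with $A_m^{\otimes(n-1)}$. As in \eqref{eqv}, $|w|\le C|F_{n-1}|_{n-1}$. Moving the $j$-th field of a word to the front produces $j-1$ commutators. Each is obtained from $w$ by applying the structure constants to one slot. As a map from $A_m$ to $A_m^{\otimes2}$, this operation has norm at most $C\varkappa\zeta^{-2}\le C\zeta$. Thus $F_n$ differs by at most $Cn\zeta|w|$ from the tensor obtained by moving its first slot to position $j$. Permutations of slots are isometries, so Lemma \ref{L5} gives
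\[
\sum_j\dot A^{(j)}(F_n)\le n\dot A^{(1)}(F_n)+Cn^2\Lambda|w||F_n|_n.
\]
On the support of $\phi$ we have
\[
n^2\Lambda\le CL_n\big(n\delta^{-1}+\nu\la v\ra^\gamma\big).
\]
In (A) this is Young's inequality. In (B) it holds because $s\le1/2$ and $\gamma\le1$ give $L_n\ge nK\delta$. In (C) and (D) it holds because $\Lambda\le3/\delta$. The reordering therefore costs at most $\ep\mathcal D_n+C_\ep L_n^2\mathcal D_{n-1}$.

\emph{Terms containing $y$.} Since $F_n=Zw$, we apply Lemma \ref{L5} with $z=Zw$, and then Lemma \ref{L4}. Note that $a\le1$ in (A) and (B), while only $|y|^2$ occurs in (C) and (D). Up to constants, the sizes are as follows.
\[
\begin{array}{c|c|c|c}
&c_R&p_R&\kappa\\\hline
\text{(A)}&R&R&1\\
\text{(B)}&(\delta^{-1}+R)\mathbf 1_{R\le CK}&1+\delta R&\delta^{-1}\\
\text{(C)}&K\mathbf 1_{R\le CK}&R&K^{1+2s-\gamma}\\
\text{(D)}&1&1&1
\end{array}
\]
The last column uses $1+2a-2s\le\gamma$ in (A), $\delta^{-1-2s}=K^{1+2s-\gamma}$ in (B), $\gamma\le2s$ in (C), and $\gamma\ge0$ throughout. We have $\varkappa(\tn h+\tn y)\le C\tn{F_n}_n$ and $\varkappa^a\le\zeta^4$. Hence these terms contribute at most
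\[
Cn\kappa\tn{F_n}_n^{2-a}\tn w^a\le\ep\nu\tn{F_n}_n^2+C_\ep(n\kappa/\nu)^{2/a}\,\nu\tn w^2\le\ep\mathcal D_n+C_\ep L_n^2\mathcal D_{n-1}.
\]

\emph{Remaining terms.} The first term of \eqref{CD} gives $Cn\delta^{-1}\|F_n\|_n^2$. In \eqref{AB} we have $K\tau+v\cdot\xi=\delta Tw$. By \eqref{Fn} and \eqref{tri}, its contribution is at most
\[
Cn\nu\tn{F_n}_n\big(\tn w+\|N_{n-1}\|_{*,n-1}\big)\le\ep\mathcal D_n+C_\ep n^2\big(\mathcal D_{n-1}+\nu\|N_{n-1}\|_{*,n-1}^2\big).
\]
Choose $\ep$ small, then $\lambda$ large, and integrate \eqref{en} in time.
\end{proof}

\begin{lemm}\label{L7}
Fix $n_0\ge10$. There are constants $M_*$ and $C_0$ with the following property. Let $M\ge M_*$ satisfy $\delta^{-2}\le M^{n_0-4}$, and put
\[
G_n=M^{(n-n_0)_+}\,n!\,(n+1)^{-5}.
\]
Suppose that for each $n$ with $n_0<n\le k$, either $X_n\le G_n$, or both $L_n\le Mn/M_*$ and $\cT_n\le G_n$. Then $X_n\le C_0G_n$ for all $n\le k$.
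\end{lemm}

\begin{proof}
Let $S_i=\sup_\cP\|F_i\|_\circ+\nu^{1/2}\big\|\sup_x\tn{F_i}_\circ\big\|_{L^2_t}$. For each fixed $i$, both $S_i$ and $X_i$ are bounded by constants.

We can write $A_{\bar m}(z)=|Ez|^2$ with $|(\partial_x^\alpha E)E^{-1}|\le C\zeta^{-|\alpha|}$ for $|\alpha|\le2$. Also $\delta\nabla_xF_i$ is a block of $F_{i+1}$. Hence, for $|\alpha|\le2$,
\[
|\partial_x^\alpha(E^{\otimes i}F_i)|\le C\delta^{-2}\zeta^{-\bar m}\big(i^2|F_i|_\circ+i|F_{i+1}|_\circ+|F_{i+2}|_\circ\big).
\]
The same holds in either velocity norm, since $E$ is independent of $v$. Extend $E^{\otimes i}F_i$ by zero and use $H^2_x\subset L^\infty_x$ and \eqref{eqv}. We get
\begin{equation}\label{sob}
S_i\le C\delta^{-2}(i^2X_i+iX_{i+1}+X_{i+2}),\qquad i\ge4.
\end{equation}
There are $n!/(i!j!p!)$ partitions with given sizes in \eqref{Fn}. We use Proposition \ref{P3} and put the factor of lower order in $L^\infty_x$. For $n\ge9$ this gives
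\begin{equation}\label{leib}
\cN_n\le C\sum_{i+j+p=n,\ i\le j<n}\frac{n!}{i!\,j!}\,C^pS_iX_j.
\end{equation}
When $j\le3$ we have $p\ge3$, and the factor $\zeta^{-\bar m}$ is absorbed by $|e|_\circ^p\le(C\zeta^{\bar m/2-1})^p$.

Choose $C_0$ so that the claim holds for $n\le n_0$ and $C_0$ is at least twice the constant in \eqref{rec}. Let $n>n_0$ and assume the claim below $n$. Constants $C'$ may now depend on $C_0$ and $n_0$. By \eqref{sob} for $i\ge n_0$, and trivially for $i<n_0$,
\[
S_i\le C'M^{(i-1)_+}i!\,(i+1)^{-3},\qquad i\le n/2.
\]
In \eqref{leib} we always have $p+\min\{i,1\}\ge1$. So for $M\ge2C$, a term with $j\ge n_0$ is at most
\[
C'n!\,M^{n-n_0-1}2^{-p}(i+1)^{-3}(j+1)^{-5}.
\]
As $j\ge(n-p)/2$, these terms add up to at most $C'G_n/M$. The terms with $j<n_0$ add up to at most $C'C^nn!\le C'G_n/M$. In the same way $\cN_{n-1}\le C'G_{n-1}$. Unless $X_n\le G_n$ is already known, \eqref{rec} now gives
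\[
X_n\le(C'/M_*+C_0/2)\,G_n.
\]
This closes the induction if $M_*$ is large.
\end{proof}

\subsection{Proof of Theorems \ref{T1}(1) and \ref{T3}}

In (A) and (D) we have $\delta=1$, $\cT_n=0$ and $L_n\le2n^q$, where $q\ge1$ is the index claimed. Lemma \ref{L7} with $n_0=10$ and $M=2M_*k^{q-1}$ gives $X_k\le(Ck^q)^k$ for all $k\ge1$. The derivatives $\nabla_x^\alpha(t\nabla_x+\nabla_v)^{\alpha'}f$ of order $k$ are components of $F_k$. At $t=1$ we have $\zeta\ge3/4$ for $|x|\le1/2$. So all $(x,v)$-derivatives of order $k$ are bounded by $(Ck^q)^k$ in $L^2(\{|x|\le1/2\}\times\RR^3)$. The Sobolev embedding gives the pointwise bounds.

The solution entered the constants only through its nondegeneracy and finitely many seminorms. The nondegeneracy is controlled by these seminorms and the lower bound on the mass density.\qed

\subsection{Proof of Theorem \ref{T2}}

Put $q=q_v$ in (B) and $q=q_x$ in (C). In both cases $q>1$, and $L_k\approx k^q$ when $K=k^{1/\beta}$ and $\nu=1$. Let $\cO_r$, $1\le r\le3$, be concentric balls of radius proportional to $r$, with $\overline{\cO_3}\subset\cO$. Since $f$ is uniformly Lipschitz near $\overline{\cO_3}\times\RR^3$, \eqref{mom} gives
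\begin{equation}\label{dec}
f\le Ce^{-c|v|^\beta}\quad\text{on }\cO_3\times\RR^3.
\end{equation}
Let $\cB_k(r)$ be the least $\cB\ge2$ such that
\[
|F_n|\le(\cB n^q)^n\quad\text{on }\cO_r\times\RR^3,\qquad1\le n\le k.
\]
In this definition the norm is Euclidean, $f$ is not rescaled, $K=n^{1/\beta}$, and the origin of $(t,x)$ is placed at the point considered. We shall show that $\cB_k(1)$ is bounded.

We use twice the following observation. Let $0<\vartheta<1$, and let $u$ be bounded on $[r_0,r_1]$ with
\[
u(r')\le E+p\log\frac1{r-r'}+(1-\vartheta)u(r)\quad\text{for }r'<r.
\]
Iterating with gaps $2^{-j}(r_1-r_0)$, $j\ge1$, gives
\begin{equation}\label{abs}
u(r_0)\le\vartheta^{-1}\Big(E+p\log\frac1{r_1-r_0}\Big)+p\vartheta^{-2}.
\end{equation}

\medskip\noindent{\bf Step 1. A rough bound.} We claim that
\begin{equation}\label{rough}
\log\cB_k(2)\le e^{Ck^2}.
\end{equation}
The hypoelliptic estimate of \cite{AMUXY0}, stated in \cite[Lemma 3.5]{AMUXY}, gives for $s_0=s(1-s)/(1+s)$
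\begin{equation}\label{hyp}
\|\la v\ra^{-1}u\|_{H^{s_0}(\RR^7)}\le C\big(\|u\|_{L^2_{t,x}H^s_v}+\|Tu\|_{L^2_{t,x}H^{-s}_v}\big).
\end{equation}
With norms on $\cO_r\times\RR^3$ and $\alpha\in\mathbb N^7$, put
\[
Y_n(r)=1+\max_{|\alpha|\le n}\|\partial^\alpha f\|_{H^{s_0}},\qquad V_n(r)=1+\max_{|\alpha|\le n}\|\la v\ra^{l+2}\partial^\alpha f\|_{L^2}.
\]
Let $n\ge10$ and $1\le|\alpha|\le n$. Let $u=\chi\partial^\alpha f$, where $\chi(t,x)$ is a cutoff between $\cO_{r'}$ and $\cO_r$. Then $Tu=Q(f,u)+Q(u,f)+\mathcal G$. By Leibniz' rule, \eqref{tri}, \eqref{up} and the Sobolev embedding for the factor of lower order,
\[
\big\|\,\|\mathcal G\|_*\big\|_{L^2_{t,x}}\le C^n(r-r')^{-1}V_{n-1}(r)V_n(r).
\]
Testing with $u$ and using \eqref{coer}, we get the same bound for $\tn u$, and then for $\|Tu\|_*$. By \eqref{up} and duality, $\|\la v\ra Tu\|_{H^{-s}_v}\le C\|Tu\|_*$. So \eqref{hyp}, applied to $\la v\ra u$, gives the same bound for $Y_n(r')$.

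Let $\vartheta=s_0/(1+s_0)$, and let $\mathcal C$ be a unit cube centred at $v_0$. On $\cO_r\times\mathcal C$ we iterate $\|\partial w\|_{L^2}\le C\|w\|_{H^{1+s_0}}^{1-\vartheta}\|w\|_{L^2}^\vartheta$ and use \eqref{dec}. This gives
\begin{equation}\label{cube}
\|\partial^\alpha f\|_{L^2(\cO_r\times\mathcal C)}\le CY_n(r)^{1-\vartheta^n}e^{-c\vartheta^n|v_0|^\beta},\qquad|\alpha|\le n.
\end{equation}
Summing over cubes, $V_n\le C^nY_n^{1-\vartheta^n}$. Hence
\[
Y_n(r')\le C^n(r-r')^{-1}Y_{n-1}(r)Y_n(r)^{1-\vartheta^n}.
\]
By \eqref{abs}, $\log Y_n(2+2^{-n})\le C^n(1+\log Y_{n-1}(2+2^{1-n}))$, so $\log Y_n(2)\le e^{Cn^2}$. Now \eqref{cube} and the Sobolev embedding give \eqref{rough}.

\medskip\noindent{\bf Step 2. Adapted coordinates.} We return to the rescaled solution. For $(t_0,x_0)\in\overline\cP$ and $v_0\in\RR^3$, introduce coordinates $\tilde z=(\tilde t,\tilde x,\tilde v)$, $|\tilde z|\le1/4$, by $x=x_0+\delta\tilde x$ and
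\begin{align*}
t&=t_0+\delta K^{-1}\tilde t,&v&=v_0+(1+\delta|v_0|)\tilde v&&\text{in (B)},\\
t&=t_0+\delta\tilde t,&v&=v_0+\tilde v+(\hat v_0\cdot\tilde v)v_0&&\text{in (C)},
\end{align*}
where $v_0=|v_0|\hat v_0$ and $|\hat v_0|=1$. In these coordinates the $Z_i$ have bounded affine coefficients. Conversely, the coordinate derivatives $\tilde\partial$ are combinations of the $Z_i$ whose coefficients are holomorphic and bounded on a fixed complex neighbourhood of the ball. In (B) and (C) respectively, this follows from
\[
|v|^2\nabla_v=v(v\cdot\nabla_v)-v\wedge(v\wedge\nabla_v),\qquad(1+\hat v_0\cdot\tilde v)\,v_0\cdot\nabla_v=(v-\tilde v)\cdot\nabla_v.
\]
When a word of length $n$ is expanded, each derivative falling on the coefficients costs a factor $Cn$, by Cauchy's estimates on $n$ nested neighbourhoods. Thus
\begin{equation}\label{word}
|F_n|\le C^n\sum_{j\le n}n^{n-j}|\tilde\partial^jf|,\qquad|\tilde\partial^nf|\le C^n\sum_{j\le n}n^{n-j}|F_j|.
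\end{equation}
Take $K=n^{1/\beta}$ in the second inequality. In (B) we then have $\delta^{-1}=n^{q_x-q_v}$, and in (C) we have $\delta^{-1}=n^{q_t-q_x}$. So a uniform bound on $\cB_k(1)$ implies the theorem.

Now let $1\le r'<r\le2$, $(t_1,x_1)\in\cO_{r'}$ and $\nu=c(r-r')$. Moving the origin within $|t|\le2\delta$, $|x|\le2$ changes $Z$ by a bounded matrix. Increasing $K$ and rescaling only multiply fields by factors at most $1$. So in this region $|F_j|\le(C\cB_j(r)j^q)^j$ whenever $1\le j\le K^\beta$. We claim that
\begin{equation}\label{pt}
|F_n|\le(C\cB_{2n}(r)n^q)^ne^{-c|v|^\beta}\quad\text{on }\cP\times\RR^3,\qquad2\le2n\le K^\beta.
\end{equation}
Indeed, \eqref{dec} and \eqref{word} give $|f|\le C\ep^2$ and $|\tilde\partial^{2n}f|\le R^{2n}$ on the coordinate ball, with $\ep=e^{-c|v_0|^\beta}$ and $R=C\cB_{2n}(r)n^q\ge4n$. On the ball of radius $\ep^{1/n}n/R$, the Taylor polynomial of degree $2n-1$ is then bounded by $C^n\ep^2$. Estimating its coefficients gives $|\tilde\partial^jf(0)|\le C^n\ep R^j$ for $j\le n$. Then \eqref{word} gives \eqref{pt}.

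\medskip\noindent{\bf Step 3. Choice of the parameters.} Let $k\ge4$, $\cB=\cB_k(r)$ and $\vartheta=\min\{\frac12,\frac{q-1}4\}$. With large constants $p$, $C_2$, $C_1$, set
\[
J=(C_2\log\cB_{4k}(r))^{1/\beta},\qquad K=Jk^{1/\beta},\qquad M=C_1(J/\nu)^p\,\cB^{1-\vartheta}k^{q-1}.
\]
Since $q>1$, we can fix $n_0$, depending only on $q$ and $\beta$, such that $\delta^{-2}\le K^2\le M^{n_0-4}$. We check the alternative of Lemma \ref{L7} for $n_0<n\le k+4$.

Suppose first that $n\ge k\cB^{-1/2}/4$. Then $L_n\le C(J/\nu)^pk^q\le Mn/M_*$. By \eqref{pt},
\[
\cT_n\le(C\cB_{4k}(r)n^q)^ne^{-cK^\beta},
\]
whereas $G_n\ge C^{-k}n^{qn}$. So $\cT_n\le G_n$ if $C_2$ is large.

Suppose next that $n<k\cB^{-1/2}/4$. Then $M\ge C_1\cB^{1+\vartheta}n^{q-1}$, so
\[
G_n\ge C^{-n}(C_1\cB^{1+\vartheta})^{n-n_0}n^{qn}.
\]
By \eqref{up} and \eqref{pt}, $X_n\le(C\cB n^q)^{n+1}$. If $(1+\vartheta)(n-n_0)\ge n+1$, this gives $X_n\le G_n$ for large $C_1$. For the finitely many other $n$, $X_n$ is bounded by a constant, and again $X_n\le G_n$ for large $C_1$.

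Lemma \ref{L7} now gives $X_n\le(CMk)^n$ for $1\le n\le k+4$. Use the coordinates of Step 2 at $(\delta,0,v_0)$. On the half ball $\tilde t\le0$ we have $\zeta\ge1/2$. By \eqref{word} and the embedding $H^4\subset L^\infty$ in dimension $7$,
\[
|F_k(\delta,0,v_0)|\le\delta^{-3/2}(CMk)^{k+4}.
\]
Recentring, undoing the rescaling and replacing $K$ by $k^{1/\beta}$ cost at most $(CJ^2/\nu)^k$. We take $k$-th roots. For large $k$ we have $(1-\vartheta)(1+4/k)\le1-\vartheta/2$, and bounded orders need no estimate. Therefore $u_k=\log\cB_k$ satisfies
\[
u_k(r')\le C\Big(1+\log\frac1{r-r'}+\log(1+u_{4k}(r))\Big)+\Big(1-\frac\vartheta2\Big)u_k(r).
\]
The orders below $k$ are included, because the right side increases with $k$.

\medskip\noindent{\bf Step 4. Conclusion.} By \eqref{abs},
\begin{equation}\label{fin}
u_k(r')\le C\Big(1+\log\frac1{r-r'}+\log(1+u_{4k}(r))\Big).
\end{equation}
With \eqref{rough} this gives $u_k(7/4)\le Ck^2$, and then $u_k(3/2)\le C\log(2k)$. Let $r_j=\frac32-2^{-j-1}$ and $w_j=u_{4^jk}(r_j)$. By \eqref{fin}, $w_j\le C(1+j)+w_{j+1}/2$. Since $2^{-j}w_j\to0$, we conclude that $u_k(1)=w_0\le C$ for all $k$.\qed

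\section{Existence of solutions with limited regularity}\label{S4}

We perturb $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ on $\TT^3=(\RR/2\pi\mathbb Z)^3$, and consider
\begin{equation}\label{src}
TF=zQ(F,F)+S,\qquad F(0)=\mu+u_0,\qquad0\le t\le1.
\end{equation}
For $z>0$, the function $f=zF$ solves \eqref{eq} wherever $S$ vanishes.

\subsection{The Cauchy problem with a source}

Fix a large $l$ such that Proposition \ref{P3} applies to all $g\ge0$ and $h$ close to $\mu$ in $L^1_{l_0}$. Let $\cX$ and $\cV$ be the spaces of $H^2(\TT^3)$ functions with values in the completions of $\mathcal S(\RR^3)$ for $\|\cdot\|$ and for $\|\cdot\|+\tn\cdot$ respectively.

\begin{lemm}\label{L8}
Let $1\le z\le2$, and let $u_0,S\ge0$ be small in $\cX$ and $L^1_t\cX$. Then \eqref{src} has a unique small solution $u=F-\mu\in C_t\cX\cap L^2_t\cV$. Its norm on $[0,t]$ is at most $C(\|u_0\|_\cX+\|S\|_{L^1(0,t;\cX)})$, and $F\ge0$.

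If all $(x,v)$-derivatives of $u_0$ and $S$ lie in $\cX$ and $L^1_t\cX$, then those of $u$ lie in $L^\infty_t\cX$. If $\gamma\le2$ and $u_0,S$ have all velocity moments in $L^1$, then $\la v\ra^pF\in L^\infty_tL^1_{x,v}$ for all $p$.
\end{lemm}

\begin{proof}
By Proposition \ref{P3}, the operator $u\mapsto Q(\mu,u)+Q(u,\mu)$ defines a bounded form on $\cV$ satisfying G\aa rding's inequality. J.-L. Lions' theorem solves the linear problem with a right side in $L^1_t\cX+L^2_t\cV'$. Energy identities are justified by mollifying in $(t,x)$ and cutting off in $v$, since both operations commute with $T$. By \eqref{tri} and the algebra property of $H^2(\TT^3)$, the operator $Q$ is bounded from $(C_t\cX\cap L^2_t\cV)^2$ to $L^2_t\cV'$. The contraction principle gives the first assertions.

Write $F=F_+-w$, where $w$ is the negative part. Then
\[
Q(F,F)=Q(F_+,F_+)-Q(F_+,w)-Q(w,F),
\]
and $(Q(F_+,F_+)+S,w)_l\ge0$ because $F_+w=0$. By \eqref{coer},
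\[
\frac d{dt}\int\|w\|^2dx\le C(1+\|u\|_\cV^2)\int\|w\|^2dx.
\]
Hence $w=0$.

For the regularity, take difference quotients along the flows of $\nabla_x$ and $t\nabla_x+\nabla_v$. These flows preserve $T$ and $Q$, and by \eqref{shift} they are bounded on $\cX$ and $\cV$. Suppose that the derivatives of order less than $n$ along these fields lie in $L^\infty_t\cX\cap L^2_t\cV$. A difference quotient $w$ of a derivative of order $n-1$ solves
\[
Tw=z\big(Q(\tilde F,w)+Q(w,F)\big)+\mathcal G,
\]
where $\tilde F$ is a translate of $F$ and $\mathcal G$ is bounded in $L^1_t\cX+L^2_t\cV'$. Since $F-\mu$ and $\tilde F-\mu$ are small, the linear estimate bounds $w$. This gives order $n$.

For the moments, let $\Psi(0)=\Psi'(0)=1$ and $\Psi''(r)=\min\{1+r,N\}^p$. Then $\Psi\approx(1+r)^2\Psi''$ uniformly in $N$. By \eqref{pov} and convexity, the mean in $\varphi$ of
\[
\Psi(|v'|^2)+\Psi(|v'_*|^2)-\Psi(|v|^2)-\Psi(|v_*|^2)
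\]
is at most $C\theta^2|v|^2|v_*|^2\Psi''(|v|^2+|v_*|^2)$. For $\gamma\le2$ this yields
\[
\int Q(F,F)\Psi(|v|^2)\,dv\le C_p\int F|v|^2dv\int F\Psi(|v|^2)\,dv.
\]
The first factor is bounded in $(t,x)$. Apply Gronwall's lemma and let $N\to\infty$.
\end{proof}

If all the derivative bounds and all the moment bounds hold, interpolation and the equation show that $zF$ is a regular solution on any open set where $S=0$. When $u_0=0$, we extend $F$ by $\mu$ for $t<0$.

\subsection{Wave packets}

Fix non-zero functions $\chi,\psi\ge0$, supported in the ball of radius $1/10$, which belong to every Gevrey class of index greater than $1$. Let $a_j=2^{-j^2}$ for $j\ge j_0$, with $j_0$ large. Below we choose speeds $R_j\ge2R_{j-1}$, integers $\xi_j\to\infty$, and functions $\psi_j\ge0$ supported in $|v-R_je_1|\le R_j/10$ with $\|\psi_j\|_{L^2}=\|\psi\|_{L^2}$. Put $t_j=2/R_j$ and
\[
\phi_j=e^{i\xi_j(x_1-(t-t_j)v_1)}\,\chi\big(x+e_1-(t-t_j)v\big)\,\psi_j(v).
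\]
Then $T\phi_j=0$. On $\mathbb Z^3$ we use one of the weights $m(n)=\la n\ra^2$ and $m(n)=\la n\ra^2e^{|n|^{s/2}}$. Let $H_m$ and $H_{1/m}$ be the corresponding weighted $L^2$ spaces of Fourier series in $x$, and let $m_j=m(\xi_je_1)$. The space $H_m$ is an algebra. Up to a factor of modulus one, the $n$-th Fourier coefficient of $\phi_j$ is
\begin{equation}\label{coef}
\hat\chi(n-\xi_je_1)\,e^{-i(t-t_j)n\cdot v}\,\psi_j(v).
\end{equation}
Since $m(n+n')\le Cm(n)m(n')$, the norms of $\phi_j$ in $H_mL^2_v$ and $H_{1/m}L^2_v$ are $O(m_j)$ and $O(1/m_j)$. Define the non-negative function
\[
\Pi=\sum_j\frac{a_j}{m_j}\,10R_j\,\mathbf 1_{\{0\le R_j(t-t_j)\le1/10\}}\big(|\phi_j|+\operatorname{Re}\phi_j\big).
\]
It has the following properties.
\begin{itemize}
\item It vanishes for $|x|\le1/2$.
\item Its norm in $L^1(0,t_{j-1};H_mL^2_v)$ is $O(a_j)$, and on $]t_j,t_{j-1}[$ only its $j$-th term is present.
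\item The quantity $m_ja_j^{-1}\int_{t_j}^{t_{j-1}}\iint\Pi\,\bar\phi_j$ tends to $c_0=\frac12\|\chi\|_{L^2}^2\|\psi\|_{L^2}^2>0$.
\end{itemize}
During the window $I_j=\{t:1\le R_j(t-t_j)\le11/10\}$, the packet $\phi_j$ is supported in $|x|\le1/3$. We take $\cO=\,]-1,1[\,\times\{|x|<1/2\}$.

\subsection{Proof of Theorem \ref{T1}(2)}

Take $m(n)=\la n\ra^2$ and
\[
R_j=2^j,\qquad\xi_j=\lceil R_j^{(1-\gamma)/4}\rceil,\qquad\psi_j(v)=R_j^{-3/2}\psi(v/R_j-e_1).
\]
Apply Lemma \ref{L8} with $z=1$, $u_0=0$ and $S=W^{-1}\Pi$. Since $a_j=R_j^{-j}$, all its hypotheses hold, and $F$ is a regular solution on $\cO$. Set
\[
p_j(t)=\frac{m_j}{a_j}\iint Wu\,\bar\phi_j\,dx\,dv.
\]
Then $p_j(t_j)=O(a_{j+1}/a_j)\to0$. On $[t_j,t_{j-1}]$ the norm of $u$ is $O(a_j)$. By \eqref{coef} and the first inequality in \eqref{up}, the norm of $\phi_j$ in $H_{1/m}$ with values in $[\,\cdot\,]$ is $O(m_j^{-1}R_j^{\gamma/2}\xi_j)$ there. The interval has length $2/R_j$. So by \eqref{tri} the collision term changes $p_j$ by
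\[
O\big(R_j^{(\gamma-1)/2}\xi_j\big)\to0.
\]
Therefore $p_j\to c_0$ on $I_j$. If $F$ were of some index $q>1$ in $x$, repeated integration by parts in $x_1$ would give
\[
|p_j|\le a_j^{-1}R_j^C\exp(-c\xi_j^{1/q})\to0\quad\text{on }I_j.
\]
This is a contradiction.\qed

\subsection{Proof of Theorem \ref{T4}}

At the frequencies needed now, collisions damp the packets exponentially, and the preceding perturbation argument works only for very small $z$. The following lemma carries a lower bound from small $z$ to $z\approx1$. For $0<\ep<1$ let
\[
\Sigma=\{z:0<|z|<3,\ |\arg z|<\pi/(2+2\ep)\}.
\]

\begin{lemm}\label{L9}
If $P$ is holomorphic on $\Sigma$, $|P|\le1$ and $0<z_0\le1$, then
\[
\int_1^2\log\frac1{|P(z)|}\,dz\le Cz_0^{-1-\ep}\log\frac1{|P(z_0)|}.
\]
\end{lemm}

\begin{proof}
The map $z\mapsto w=z^{1+\ep}/(9^{1+\ep}-z^{2+2\ep})$ sends $\Sigma$ conformally onto the right half plane. It sends $[1,2]$ to a compact interval $I\subset\,]0,\infty[$, and $z_0$ to $w_0\approx z_0^{1+\ep}$. In the variable $w$, $-\log|P|$ is a non-negative harmonic function $h$ plus the sum of the Green functions $G(\cdot,a)$ of the zeros $a$. Harnack's inequality gives $h\le Cw_0^{-1}h(w_0)$ on $I$. For $w>0$ we have $G(w,a)=\frac12\log(1+4w\operatorname{Re}a/|w-a|^2)$, and so
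\[
\int_IG(w,a)\,dw\le\frac{C\operatorname{Re}a}{1+|a|^2}\le Cw_0^{-1}G(w_0,a).\qedhere
\]
\end{proof}

Write $F=\mu+\mu^{1/2}g$, and
\[
\Gamma(g,h)=\mu^{-1/2}Q(\mu^{1/2}g,\mu^{1/2}h),\qquad Lg=-\Gamma(\mu^{1/2},g)-\Gamma(g,\mu^{1/2}).
\]
The operator $L$ is symmetric and non-negative in $L^2$. With $d(v,w)^2=|v-w|^2+\frac14(|v|^2-|w|^2)^2$, define
\[
|g|_N^2=\|g\|^2_{L^2_{\gamma/2+s}}+\iint_{d\le1}(\la v\ra\la w\ra)^{\frac{\gamma+2s+1}2}\frac{|g(v)-g(w)|^2}{d(v,w)^{3+2s}}\,dv\,dw.
\]
For our kernels, Gressman and Strain \cite[Theorem 2.1 and Section 2]{GS} proved
\begin{gather*}
|(\Gamma(g,h),w)_{L^2}|\le C\|g\|_{L^2}|h|_N|w|_N,\\
(Lg,g)_{L^2}+\|g\|_{L^2}^2\approx|g|_N^2\ge c\|g\|^2_{H^s_{\gamma/2}}.
\end{gather*}

\medskip\noindent{\bf Proof of (1).} Take $m(n)=\la n\ra^2e^{|n|^{s/2}}$ and
\[
R_j=2^{2^j},\qquad\lambda_j=R_j^2,\qquad\xi_j=\lceil\lambda_j^{q_x}\rceil,\qquad\psi_j(v)=\psi(v-R_je_1).
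\]
Here $q_x=(3+2s-\gamma)/(4s)>1$, $\xi_jR_j\approx\lambda_j^{q_t}$ and $m_j\le e^{\lambda_j}$. Fix $\ep$ so small that $1+3\ep<q_x$ and $(1+3\ep)(q-\ep')<q$ for $q=q_x$ and $q=q_t$. For $z\in\Sigma$ we solve
\begin{equation}\label{cz}
Tg+zLg=z\Gamma(g,g)+\Pi,\qquad g(0)=0.
\end{equation}
We have $\operatorname{Re}(z(Lg,g))\ge c_\ep|z|(Lg,g)$. Hence, if $j_0$ is large, the contraction argument of Lemma \ref{L8} applies uniformly in $z\in\Sigma$, in the norm
\[
\sup_t\|g\|_{H_mL^2_v}+|z|^{1/2}\|g\|_{L^2_tH_mN}.
\]
The solution $g^z$ is holomorphic in $z$, being a locally uniform limit of holomorphic iterates. Its norm on $[0,t_j]$ is $O(a_{j+1})$.

For $z\in[1,2]$, \eqref{up} shows that $\mu^{1/2}g^z$ is the solution of Lemma \ref{L8} with $S=\mu^{1/2}\Pi$. All $(x,v)$-derivatives of this source are in $L^1_t\cX$, and the bound on $g^z$ gives a Gaussian moment. So $z(\mu+\mu^{1/2}g^z)$ is a regular solution on $\cO$ which satisfies \eqref{mom} with $\beta=2$.

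We now estimate the packets in the norm $N$. If $|v-Re_1|\le2$ and $d(v,w)\le1$, then $R|v_1-w_1|\le Cd(v,w)$. In particular the set $\{w:d(v,w)\le r\}$ has measure $O(r^3/R)$ for $r\le1$. It follows that
\[
|e^{i\eta\cdot v}\psi(v-Re_1)|_N^2\le CR^{\gamma+2s}\big(1+|\eta_1|/R+|\eta_2|+|\eta_3|\big)^{2s}.
\]
By \eqref{coef} and the choice of $\xi_j$,
\begin{equation}\label{act}
m_j^2\int_{t_j}^{t_j+2/R_j}\|\phi_j\|^2_{H_{1/m}N}\,dt\le CR_j^{\gamma+2s-1}(1+\xi_j/R_j^2)^{2s}\le C\lambda_j.
\end{equation}
Let $\chi_0\ge0$ be supported in $[1,11/10]$, of integral one, and in every Gevrey class of index greater than $1$. Define
\[
P_j(z)=\frac{m_j}{a_j}\int R_j\chi_0(R_j(t-t_j))\iint g^z\,\bar\phi_j\,dx\,dv\,dt.
\]
This function is holomorphic on $\Sigma$ and $|P_j|\le C/a_j$. Testing \eqref{cz} with $\phi_j$ and using \eqref{act}, we get
\[
|P_j(z)-c_0|\le o(1)+Ca_j^{-1}(|z|\lambda_j)^{1/2}.
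\]
So $|P_j(z_j)|\ge c_0/2$ at $z_j=ca_j^2/\lambda_j$. Since $a_j^{-1}=\lambda_j^{o(1)}$, Lemma \ref{L9} gives
\[
\lambda_j^{-1-2\ep}\int_1^2\log\frac C{a_j|P_j(z)|}\,dz\longrightarrow0.
\]
By Fatou's lemma there is $z\in[1,2]$ such that
\begin{equation}\label{low}
|P_j(z)|\ge\exp(-\lambda_j^{1+2\ep})\quad\text{for infinitely many }j.
\end{equation}

Fix this $z$ and let $n=\lceil\lambda_j^{1+3\ep}\rceil$. Choose $q'>1$ with $(1+3\ep)q'<q_x$. Suppose that $F$ is of index $q_x-\ep'$ in $x$, or of index $q_t-\ep'$ in $t$. Integrate by parts $n$ times in $x_1$ or in $t$ in the definition of $P_j$. This gains respectively the factor
\[
\Big(C\,\frac{n^{q_x-\ep'}+n^{q'}}{\xi_j}\Big)^n\qquad\text{or}\qquad\Big(C\,\frac{n^{q_t-\ep'}+R_jn^{q'}}{\xi_jR_j}\Big)^n.
\]
Both are at most $e^{-n}$ for large $j$. Since $\mu^{-1/2}\le e^{C\lambda_j}$ on the support of $\psi_j$, we obtain $|P_j(z)|\le\exp(C\lambda_j-\lambda_j^{1+3\ep})$. This contradicts \eqref{low}.

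\medskip\noindent{\bf Proof of (2).} Keep the same weight $m$. Take $\xi_j=2^{2^j}$, $\lambda_j=\xi_j^{2s}$ and $\phi_j=e^{i\xi_j(x_1-tv_1)}\psi(v)$. Fix $\ep$ with $(1+3\ep)(\frac1{2s}-\ep')<\frac1{2s}$. Solve \eqref{cz} without source and with
\[
g(0)=\sum_j\frac{a_j}{m_j}\big(1+\cos(\xi_jx_1)\big)\psi(v).
\]
For $z\in[1,2]$ this gives, as before, a regular solution on $]0,1[\times\TT^3$. We have $m_j^2\|\phi_j\|^2_{H_{1/m}N}\le C\lambda_j$ for $0\le t\le1$, which replaces \eqref{act}. Define
\[
P_j(z)=\frac{m_j}{a_j}\iint g^z\,\bar\phi_j\,dx\,dv\Big|_{t=1/2}.
\]
By orthogonality, the same expression at $t=0$ is a positive constant independent of $j$. So \eqref{low} holds again for some $z\in[1,2]$. If the corresponding solution were of index $\frac1{2s}-\ep'$ in $x$, integration by parts in $x_1$ would give the same contradiction.\qed

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, Entropy dissipation and long-range interactions, Arch. Ration. Mech. Anal. 152 (2000), 327--355.

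\bibitem{AMUXY0} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, Uncertainty principle and kinetic equations, J. Funct. Anal. 255 (2008), 2013--2066.

\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, Regularizing effect and local existence for non-cutoff Boltzmann equation, Arch. Ration. Mech. Anal. 198 (2010), 39--123; arXiv:0909.1229.

\bibitem{AMUXY3} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, Boltzmann equation without angular cutoff in the whole space: III, Qualitative properties of solutions, arXiv:1008.3442.

\bibitem{AMSY} R. Alonso, Y. Morimoto, W. Sun, T. Yang, Non-cutoff Boltzmann equation with polynomial decay perturbations, Rev. Mat. Iberoam. 37 (2021), 189--292.

\bibitem{CaoLX} H. Cao, W.-X. Li, C.-J. Xu, Analytic smoothing effect of the spatially inhomogeneous Landau equations for hard potentials, arXiv:2205.02992.

\bibitem{CHLZ} H. Chen, X. Hu, W.-X. Li, J. Zhan, Gevrey smoothing effect for the spatially inhomogeneous Boltzmann equations without cut-off, arXiv:1805.12543.

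\bibitem{CLX} J.-L. Chen, W.-X. Li, C.-J. Xu, Sharp regularization effect for the non-cutoff Boltzmann equation with hard potentials, arXiv:2305.02861.

\bibitem{CH} Y. Chen, L. He, Smoothing effect for Boltzmann equation with full-range interactions, arXiv:1007.3892.

\bibitem{DLL} R. Duan, W.-X. Li, L. Liu, Gevrey regularity of mild solutions to the non-cutoff Boltzmann equation, arXiv:2105.00474.

\bibitem{GS} P. T. Gressman, R. M. Strain, Global classical solutions of the Boltzmann equation without angular cut-off, J. Amer. Math. Soc. 24 (2011), 771--847.

\bibitem{He} L.-B. He, Sharp bounds for Boltzmann and Landau collision operators, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 1253--1341.

\bibitem{HJL} L.-B. He, J. Ji, W.-X. Li, On the Boltzmann equation with soft potentials: existence, uniqueness and smoothing effect of mild solutions, arXiv:2410.13205.

\bibitem{H} F. H\'erau, Short and long time behavior of the Fokker--Planck equation in a confining potential and applications, J. Funct. Anal. 244 (2007), 95--118.

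\bibitem{HTT} F. H\'erau, D. Tonon, I. Tristani, Regularization estimates and Cauchy theory for inhomogeneous Boltzmann equation for hard potentials without cut-off, arXiv:1710.01098.

\bibitem{IS} C. Imbert, L. Silvestre, Global regularity estimates for the Boltzmann equation without cut-off, J. Amer. Math. Soc. 35 (2022), 625--703.

\bibitem{LLW} W.-X. Li, L. Liu, H. Wang, On the radius of analyticity and Gevrey regularity for the Boltzmann equation, arXiv:2601.13560.

\bibitem{V} C. Villani, Hypocoercivity, Mem. Amer. Math. Soc. 202 (2009), no. 950.

\bibitem{ZY} T.-F. Zhang, Z. Yin, Gevrey regularity for solutions of the non-cutoff Boltzmann equation: spatially inhomogeneous case, arXiv:1304.2971.

\end{thebibliography}

\end{document}
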